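\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}
\numberwithin{remark}{section}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\cC{\mathcal{C}}
\newcommand\cF{\mathcal{F}}
\newcommand\cH{\mathcal{H}}
\newcommand\cW{\mathcal{W}}
\newcommand\EE{\boldsymbol{E}}
\newcommand\ONE{\mathbf{1}}
\newcommand\loc{\mathrm{loc}}
\newcommand\ud{\,\mathrm{d}}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\ext{ext}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}

\title[Global attraction to screw dislocations]
{Global attraction to screw dislocations in the elastodynamic Peierls--Nabarro model}
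\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the wave equation in a half-plane with the boundary condition $\partial_yu=W'(u)$, where $W$ is periodic with nondegenerate wells. This is the Peierls--Nabarro model of a screw dislocation, with inertia and without friction. We prove that every finite energy perturbation of a static or moving dislocation, however large, relaxes to this dislocation up to translations, and that every finite energy solution with zero Burgers vector scatters. No symmetry, spectral condition or genericity is assumed. Both results follow from a Liouville theorem for solutions which emit no radiation. In particular, dislocation dipoles always annihilate, and there are neither breathers nor wobbling dislocations.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{General setting}
We study the long time behavior of the elastodynamic Peierls--Nabarro model
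\begin{equation}\label{eq:PN}
\begin{cases}
\partial_t^2u-\partial_x^2u-\partial_y^2u=0 & \mbox{for $t\in\R$, $(x,y)\in\Pi=\R\times(0,\infty)$,}\\
\partial_yu=W'(u) & \mbox{for $y=0$.}
\end{cases}
\end{equation}
The unknown $u$ is the antiplane displacement of an elastic half-space, and its trace $\eta=u|_{y=0}$ is the \emph{slip} along the glide plane. Throughout the paper, the misfit potential satisfies
\begin{equation}\label{on:W}
\begin{cases}
\mbox{$W:\R\to\R$ is $1$-periodic and of class $\cC^3$,}\\
\mbox{$W(0)=0$, $W>0$ on $(0,1)$, and $W''(0)=1$.}
\end{cases}
\end{equation}
Any positive value of $W''(0)$ is reduced to $1$ by a dilation of $(t,x,y)$. We write $\jap x=(1+x^2)^{1/2}$. The following facts are due to Cabr\'e and Sol\`a-Morales~\cite{CS}; see also~\cite[Section 2]{CCK}.

\begin{lemma}[Static dislocation]\label{le:U}
There exists a classical static solution $U:\overline\Pi\to(0,1)$ of~\eqref{eq:PN} whose trace $\Theta$ satisfies
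\[
\lim_{-\infty}\Theta=0,\quad\lim_{+\infty}\Theta=1,\quad 0<\Theta'(x)\leq C\jap x^{-2}.
\]
Bounded weak static solutions are classical. Any static solution with values in $[0,1]$ whose trace tends to $0$ at $-\infty$ and to $1$ at $+\infty$ is a translate of $U$.
\end{lemma}

For $c\in(-1,1)$, set
\[
\gamma=(1-c^2)^{-1/2},\quad U_c(x,y)=U(\gamma x,y),\quad\Theta_c(x)=\Theta(\gamma x).
\]
Then $U_c(x-ct-x_0,y)$ solves~\eqref{eq:PN}; it is a screw dislocation gliding at the speed~$c$. The model formally conserves the energy
\[
\frac12\int_\Pi\left[(\partial_tu)^2+|\nabla u|^2\right]+\int_\R W(\eta).
\]
This quantity is infinite for a dislocation, because $\int\Theta'\neq0$ implies $\partial_xU\notin L^2(\Pi)$. Perturbations are measured in the energy space $\EE=\cH\times L^2(\Pi)$, where
\[
\cH=\left\{v\in H^1_\loc(\overline\Pi):\ \|v\|_{\cH}^2=\|\nabla v\|_{L^2(\Pi)}^2+\|v(\cdot,0)\|_{L^2(\R)}^2<\infty\right\}.
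\]
Traces of elements of $\cH$ belong to $H^{1/2}(\R)$. Two translates of $(U_c,-c\partial_xU_c)$ differ by an element of $\EE$.

\begin{definition}
Let $\nu\in\{0,1\}$ and $c\in(-1,1)$. A weak solution $u$ of~\eqref{eq:PN} is \emph{of type $(\nu,c)$} if
\[
v=u-\nu U_c(x-ct,y)\quad\mbox{satisfies}\quad(v,\partial_tv)\in\cC(\R,\EE).
\]
The integer $\nu$ is the Burgers vector. For $\nu=0$ the speed plays no role, and we speak of solutions \emph{of type $0$}.
\end{definition}

Every element of $\EE$ is the initial value of $(v,\partial_tv)$ for a unique solution of type $(\nu,c)$, see Proposition~\ref{pr:cauchy}.

\subsection{Main results}
Our first result says that the dislocation attracts all its finite energy perturbations.

\begin{theorem}[Global attraction]\label{th:1}
Assume~\eqref{on:W}. Let $c\in(-1,1)$ and let $u$ be any solution of type $(1,c)$. There exists a $\cC^1$ function $z:\R\to\R$ such that, as $t\to\pm\infty$, it holds $\dot z(t)\to c$,
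\begin{equation}\label{eq:th1a}
\|\eta(t,\cdot+z(t))-\Theta_c\|_{L^p(\R)}\to0\quad\mbox{for all $2<p<\infty$,}
\end{equation}
and
\begin{equation}\label{eq:th1b}
(u,\partial_tu)(t,\cdot+z(t),\cdot)-(U_c,-c\partial_xU_c)\rightharpoonup0\quad\mbox{weakly in $\EE$.}
\end{equation}
\end{theorem}

\begin{remark}
The perturbation is not assumed to be small. It may contain any number of dipoles and any finite amount of kinetic energy. Since~\eqref{eq:th1a} holds on the whole line, no other coherent structure survives anywhere on the glide plane. The limiting speed equals $c$ because a change of speed would cost an infinite energy.
\end{remark}

We call \emph{free wave} a solution of type $0$ of the linear problem obtained by replacing $W'(u)$ by $u$ in~\eqref{eq:PN}. Free waves conserve the norm of $\EE$.

\begin{theorem}[Scattering]\label{th:2}
Assume~\eqref{on:W}. For any solution $u$ of type $0$, there exist free waves $v_\pm$ such that
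\[
\lim_{t\to\pm\infty}\|(u,\partial_tu)(t)-(v_\pm,\partial_tv_\pm)(t)\|_{\EE}=0.
\]
\end{theorem}

Both theorems rest on a rigidity statement. A boundary oscillation $e^{i(\tau t+\xi x)}$ radiates into the bulk when $|\tau|>|\xi|$, which motivates the next definition. The \emph{spectrum} of a tempered distribution is the support of its Fourier transform.

\begin{definition}
A tempered distribution in the variables $(t,x)$ is \emph{spacelike} if its spectrum lies in $\{|\tau|\leq|\xi|\}$. A solution of~\eqref{eq:PN} is \emph{nonradiative} if $\eta$ and $W'(\eta)$ are spacelike.
\end{definition}

\begin{theorem}[Liouville theorem]\label{th:3}
Assume~\eqref{on:W}. A nonradiative solution of type $0$ vanishes identically. A nonradiative solution of type $(1,c)$ equals $U_c(x-ct-x_0,y)$ for some $x_0\in\R$.
\end{theorem}

\begin{remark}
Theorem~\ref{th:3} assumes no decay, compactness or regularity beyond the energy class. On the other hand, we obtain no rate in Theorem~\ref{th:1}, we do not claim that $z(t)-ct$ converges, and we do not prove scattering of the radiation when $\nu=1$. Burgers vectors $|\nu|\geq2$ and edge dislocations are not treated.
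\end{remark}

\subsection{References}
The static model goes back to Peierls~\cite{Pe} and Nabarro~\cite{Na}. Eshelby found the moving profiles~\cite{E49} and initiated the study of accelerated motion~\cite{E53}. The boundary integral form of~\eqref{eq:PN} is the dynamic Peierls--Nabarro equation of Pellegrini~\cite{P10}. Its relaxation to steady motion has been investigated by collective variable approximations~\cite{P14}, and Josien~\cite{J2} studied its well-posedness and its numerical solution. Static solutions are analyzed in~\cite{To,CS,CCK}.

The rigorous results on long time dynamics that we know of neglect inertia. For the gradient flow $\partial_t\eta+|\partial_x|\eta+W'(\eta)=0$ with the sinusoidal potential, Gao and Liu~\cite{GL} proved exponential convergence to a dislocation for data lying between two of its translates. We refer to~\cite{J1} for travelling waves of overdamped equations and to~\cite{GM,PV,CDP} for several dislocations. These works use the comparison principle, which is not available for~\eqref{eq:PN}. To our knowledge, the attraction to the dislocation was not known for~\eqref{eq:PN}, even for small perturbations and the sinusoidal potential.

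Theorem~\ref{th:1} is also an instance of the conjecture of global attraction to solitons for translation invariant Hamiltonian equations, surveyed in~\cite{KKop}. Outside of integrable models, the basic examples concern a wave field coupled to a rigid particle under the Wiener condition~\cite{KS}. Here the core of the soliton is free to deform, to split, or to interact with dipoles.

Several ideas of the proof have earlier sources. The reduction of asymptotic stability to a Liouville theorem is due to Martel and Merle~\cite{MM}. That limiting trajectories have no spectrum in the radiating zone is the first step of the method of Komech and Komech~\cite{KK} for point nonlinearities. Their second step, the Titchmarsh theorem, does not apply to the noncompact and nonconvex set $\{|\tau|\leq|\xi|\}$. The spectral gap of boundary traces is also used, together with analyticity, in the linear Rellich theorem of~\cite{BFHT}. Our choice of a solution of almost minimal energy is in the spirit of~\cite{KeM}, Lemma~\ref{le:coer} is related to the logarithmic lower bounds of~\cite{ABS}, and Lemma~\ref{le:free} is a smoothing estimate in the sense of Kato~\cite{Ka}.

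\section{Energy estimates around the dislocation family}\label{S:2}
\subsection{The linear problem}
On the boundary we use the null coordinates and their dual variables
\[
a=\frac{t+x}2,\quad b=\frac{t-x}2,\qquad\alpha=\tau+\xi,\quad\beta=\tau-\xi.
\]
\emph{Null lines} are those on which $a$ or $b$ is constant, and \emph{horizontal lines} those on which $t$ is constant. Convolutions are taken with respect to $\ud a\ud b$, and $\chi(D)$ is the Fourier multiplier in $(t,x)$ with symbol $\chi$. For $|\xi|>|\tau|$, set $\kappa=\sqrt{\xi^2-\tau^2}$. Define
\[
k(\sigma)=\frac2\pi\int_0^\infty e^{-\sigma s}\Big(1-\frac{\ONE_{s<1}}{\sqrt{1-s^2}}\Big)\ud s,\qquad K(a,b)=k(2\sqrt{ab})\,\ONE_{a>0,\,b>0},
\]
and $\mu(r)=r^{-1/2}(1+r)^{-1}$.

\begin{lemma}\label{le:K}
For $|\arg\sigma|\leq\theta<\frac\pi2$, it holds $|k(\sigma)|+|\sigma k'(\sigma)|\leq C_\theta\,\mu(|\sigma|^2)$. Moreover, $\int_0^\infty K(a,b)\ud a=0$, and for $\re\lambda_1>0$, $\re\lambda_2>0$,
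\begin{equation}\label{eq:laplace}
\iint K(a,b)e^{-\lambda_1a-\lambda_2b}\ud a\ud b=\frac1{1+\sqrt{\lambda_1}\sqrt{\lambda_2}}.
\end{equation}
\end{lemma}
\begin{proof}
The density defining $k$ is locally integrable, bounded at infinity, and $O(s^2)$ at the origin, which gives the bound. Next,
\[
\frac\pi2\int_0^\infty\sigma k(\sigma)\ud\sigma=\Big[\frac{\sqrt{1-s^2}-1}s\Big]_0^1+\int_1^\infty\frac{\ud s}{s^2}=0.
\]
Expanding the exponential on $(0,1)$ gives $k(\sigma)=\sum_{j\geq1}(-1)^{j-1}\Gamma(j/2)^{-2}(\sigma/2)^{j-2}$. Termwise integration proves~\eqref{eq:laplace} for large real $\lambda_1,\lambda_2$, and the general case follows by analyticity.
\end{proof}

Since $\re(\sqrt{\lambda_1}\sqrt{\lambda_2})>0$, the Fourier transform $\widehat K$ is a function, smooth outside $\{\alpha\beta=0\}$, such that
\begin{equation}\label{on:Khat}
|\widehat K|\leq\min(1,|\alpha\beta|^{-1/4}),\qquad\widehat K=(1+\kappa)^{-1}\quad\mbox{for $|\xi|>|\tau|$.}
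\end{equation}
From $|K|\leq C(t^2-x^2)^{-1/2}$, we also have
\begin{equation}\label{on:Kt}
\|K(t,\cdot)\|_{L^1_x}\leq C,\qquad\|K(t,\cdot)\|_{L^{4/3}_x}\leq Ct^{-1/4}.
\end{equation}

\begin{lemma}\label{le:free}
The trace $w_L$ of the free wave with data $\vec v_0\in\EE$ satisfies
\begin{equation}\label{eq:kato}
\|w_L\|_{H^{1/2}(\R^2)}+\|\partial_tw_L\|_{L^2_tH^{-1/2}_x}\leq C\|\vec v_0\|_{\EE}.
\end{equation}
If $(v,\partial_tv)\in L^\infty_\loc(\R,\EE)$ solves the wave equation with data $\vec v_0$ and boundary condition $\partial_yv=v-g$, where $g\in L^2_\loc(\R,L^2)$, then its trace $w$ satisfies
\begin{equation}\label{eq:duhamel}
w=w_L+K*(g\ONE_{t>0})\quad\mbox{for $t>0$.}
\end{equation}
\end{lemma}
\begin{proof}
The functions $e^{i\xi x}(m\cos my+\sin my)/\jap m$, $m>0$, diagonalize the Laplacian with the condition $\partial_yv=v$. Thus, with $\omega=\sqrt{\xi^2+m^2}$,
\[
w_L=\sum_\pm\iint e^{i\xi x\pm i\omega t}\frac m{\omega\jap m}A_\pm(\xi,m)\ud m\ud\xi,\qquad\|A_\pm\|_{L^2}\leq C\|\vec v_0\|_{\EE}.
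\]
For a weight $q=q(|\tau|,\xi)$, the change of variable $\tau=\pm\omega$ gives
\[
\iint q|\widehat w_L|^2\ud\tau\ud\xi=C\sum_\pm\iint\frac{q\,m}{\omega\jap m^2}|A_\pm|^2\ud m\ud\xi.
\]
The fraction is bounded for $q=1+\omega$ and for $q=\omega^2/\jap\xi$, which proves~\eqref{eq:kato}. For~\eqref{eq:duhamel}, we may assume that $\vec v_0=0$ and that $g$ vanishes for large times. After multiplication by $e^{-\lambda t}\ONE_{t>0}$ and Fourier transform, $v$ is proportional to $e^{-y\sqrt{\lambda+i\alpha}\sqrt{\lambda+i\beta}}$. The boundary condition and~\eqref{eq:laplace} give the result.
\end{proof}

\subsection{The conservation law on polygonal curves}
Let $G(s)=s-W'(s)$. By~\eqref{on:W},
\begin{equation}\label{on:G}
G(n)=n\quad\mbox{for $n\in\Z$,}\qquad|G'(s)|\leq C\dist(s,\Z).
\end{equation}
For a solution of type $(\nu,c)$, we set
\[
w=v|_{y=0}=\eta-\nu\Theta_c(x-ct),\qquad g=G(\eta)-G(\nu\Theta_c(x-ct)).
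\]
Then $v$ solves the wave equation with $\partial_yv=w-g$ on the boundary.

Let $t'=\gamma(t-cx)$, $x'=\gamma(x-ct)$ be the coordinates of the rest frame. For a function $\eta=\nu\Theta+w$ of one variable, with $w\in H^{1/2}(\R)$, define
\[
\cF(\eta)=\frac12\||\partial_x|^{1/2}w\|_{L^2}^2+\int\cW,\qquad\cW=W(\nu\Theta+w)-W(\nu\Theta)-W'(\nu\Theta)w.
\]
A curve $\Sigma$ in the $(t,x)$ plane is \emph{admissible} if it is a graph over $x$ made of finitely many horizontal or null pieces, the two unbounded ones being horizontal. In the rest frame it is a graph $t'=f(x')$ with $|f'|\leq1$. We denote by $v^\Sigma(x',y)$, $\eta^\Sigma(x')$, and so on, the restrictions to $\Sigma$. The \emph{translates} of $\Sigma$ are obtained by adding a constant to $f$. Harmonic extension to $\Pi$ is denoted by $\ext$.

\begin{proposition}\label{pr:cauchy}
For any data in $\EE$, there is a unique weak solution such that $(v,\partial_tv)\in L^\infty_\loc(\R,\EE)$, and it is of type $(\nu,c)$. There is a constant $E$, called its energy, such that
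\begin{equation}\label{eq:flux}
E=\cF(\eta^\Sigma)+\frac12\int_\Pi|\nabla(v^\Sigma-\ext w^\Sigma)|^2+\frac12\int_\Pi(1-f'^2)|(\partial_{t'}v)^\Sigma|^2
\end{equation}
for every horizontal line, and for almost every translate of any admissible curve.
\end{proposition}
\begin{proof}
In the variables $(t,x-ct,y)$, the equation for $v$ is autonomous and its nonlinearity is globally Lipschitz. The right-hand side of~\eqref{eq:flux} on horizontal lines is its Hamiltonian. It controls the square of the norm of $\EE$ up to $C\|w\|_{L^2}^2$, and
\[
\|w\|_{L^2}^2\leq\epsilon\|\partial_yv\|_{L^2(\Pi)}^2+C_\epsilon\|v\|_{L^2(0<y<1)}^2.
\]
Hence the Galerkin method and the Gronwall lemma give a global weak solution whose Hamiltonian never exceeds its initial value. Uniqueness of $w$, and then of $v$, follows from~\eqref{eq:duhamel}, \eqref{on:Kt} and the Gronwall lemma.

Next, we claim that $\partial_{t'}e=\partial_{x'}j$ in $\mathcal D'(\R^2)$, where
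\[
e=\frac12\int_0^\infty\left[(\partial_{t'}v)^2+(\partial_{x'}v)^2+(\partial_yv)^2\right]\ud y+\cW,\qquad j=\int_0^\infty\partial_{t'}v\,\partial_{x'}v\ud y.
\]
To see this, mollify the equation in $(t,x)$ and multiply by $\partial_{t'}v_\epsilon$. Since $w\in H^{1/2}_\loc(\R^2)$, we have $\partial_{t'}w_\epsilon\to\partial_{t'}w$ in $H^{-1/2}_\loc$. Moreover, $(\partial_w\cW(w))_\epsilon$ and $\partial_w\cW(w_\epsilon)$ have the same weak limit in $H^{1/2}_\loc$. So the boundary term tends to $\partial_{t'}\cW$, and the claim follows.

As $e,j\in L^\infty_\loc(\R,L^1)$, the flux $\int_\Sigma(e+f'j)\ud x'$ has one and the same value $E$ on almost every translate of every admissible curve. Completing the square and splitting off the harmonic part of $v^\Sigma$ shows that this flux is the right-hand side of~\eqref{eq:flux}. Finally, $(v,\partial_tv)$ is weakly continuous and $w\in\cC(\R,L^2)$, so the Hamiltonian is at most $E$ at every time. It cannot be smaller than $E$ at some time, by uniqueness and the Galerkin construction started at that time. Its constancy gives strong continuity.
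\end{proof}

For solutions of type $0$, we take $c=0$ in this proposition. Then $E$ is the physical energy and the flux density $e+f'j$ is nonnegative.

\subsection{Coercivity for large perturbations}
Let $\delta_h\eta=\eta(\cdot+h)-\eta$. Using $|\partial_x|\Theta=-W'(\Theta)$, we find
\begin{equation}\label{eq:F}
\cF(\eta)=\frac1{2\pi}\int_0^\infty\left(\|\delta_h\eta\|_{L^2}^2-\nu\|\delta_h\Theta\|_{L^2}^2\right)\frac{\ud h}{h^2}+\int W(\eta)-\nu\int W(\Theta).
\end{equation}
In particular, $\cF$ is translation invariant.

\begin{lemma}\label{le:coer}
If $\cF(\eta)\leq E$, then $\|\eta-\nu\Theta(\cdot-z)\|_{H^{1/2}}\leq C(E)$ for some $z\in\R$. In particular, $\cF$ is bounded from below.
\end{lemma}
\begin{proof}
Let $n(x)$ be an integer nearest to $\eta(x)$, and let $Q=1+\|\eta-n\|_{L^2}^2$. Then $Q\leq1+C\int W(\eta)$. The function $n-\nu\ONE_{x>0}$ is integer valued and square integrable, hence integrable, and $\int\delta_hn=\nu h$. Setting $d(h)=\int(\delta_hn)_-$ for $h>0$, we have
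\[
\|\delta_hn\|_{L^2}^2\geq\|\delta_hn\|_{L^1}=\nu h+2d(h).
\]
Since $\|\delta_h\eta\|_{L^2}\geq\|\delta_hn\|_{L^2}-2\sqrt Q$, it follows that
\[
\|\delta_h\eta\|_{L^2}^2\geq\nu h+d(h)-4\sqrt{Qh}-8Q.
\]
We use this in~\eqref{eq:F} for $h>Q$, together with $\|\delta_h\Theta\|_{L^2}^2\leq\min(h,Ch^2)$, and obtain
\[
\int_0^Q\|\delta_h\eta\|_{L^2}^2\frac{\ud h}{h^2}+\int_Q^\infty d(h)\frac{\ud h}{h^2}+2\pi\int W(\eta)\leq C+\log Q.
\]
Thus $Q\leq C$. As $d(h)\leq2\|\delta_h\eta\|_{L^2}^2+8Q$, we get $\int_0^\infty d(h)(1+h)^{-2}\ud h\leq C$. After integration by parts, this shows that there is $H\in[1,C]$ such that $\int_0^{2H}d<H^2/4$. With $I_j=[jH,(j+1)H)$, we deduce
\[
\sum_{j\in\Z}T_j<\frac{H^2}4,\qquad\mbox{where}\quad T_j=\int_{I_j}\int_{I_{j+1}}(n(x)-n(\tilde x))_+\ud\tilde x\ud x.
\]
Let $m_j$ be an integer median of $n$ on $I_j$. If $m_j>m_{j+1}$, then $T_j\geq H^2/4$. So $(m_j)$ is nondecreasing, and $m_j=\nu\ONE_{j\geq j_0}$ for some $j_0$. If $m_{j-1}=m_j=m_{j+1}$, then $\frac H2\int_{I_j}|n-m_j|\leq T_{j-1}+T_j$. Hence, for $z=j_0H$, the set $Z=\{n\neq\nu\ONE_{x>z}\}$ has measure at most $3H$.

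Let $\tilde w=\eta-\nu\Theta(\cdot-z)$. Then $\|\tilde w\|_{L^2(\R\setminus Z)}\leq C$. Also $\int_0^{4H}\|\delta_h\tilde w\|_{L^2}^2\ud h\leq C$, by the bound for $h\leq1$ and the triangle inequality. For $x\in Z$, we average
\[
\tilde w(x)^2\leq2(\delta_h\tilde w(x))^2+2\tilde w(x+h)^2
\]
over those $h\in(0,4H)$ for which $x+h\notin Z$, a set of measure at least $1$. Integrating over $Z$ gives $\|\tilde w\|_{L^2}\leq C$. The definition of $\cF$ and its translation invariance then bound $\||\partial_x|^{1/2}\tilde w\|_{L^2}$.
\end{proof}

\begin{lemma}\label{le:bounds}
For any solution of type $(\nu,c)$, there is a function $z:\R\to\R$ such that
\begin{equation}\label{eq:bound}
\|(u,\partial_tu)(t)-\nu(U_c,-c\partial_xU_c)(\cdot-z(t),\cdot)\|_{\EE}\leq C,
\end{equation}
and $|z(t+h)-z(t)|\leq C$ for $|h|\leq1$. Call the solution \emph{centered} if $\nu=0$ or if $z(t)-ct$ is bounded. In that case
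\begin{equation}\label{eq:null}
\|w\|_{L^p(\ell)}\leq C_p\quad(2\leq p<\infty),\qquad\|g\|_{L^p(\ell)}\leq C_p\quad(1\leq p<\infty),
\end{equation}
for every horizontal line $\ell$ and almost every null line $\ell$. For $\nu=0$, the constants depend only on $W$ and on an upper bound for $E$.
\end{lemma}
\begin{proof}
On horizontal lines, $f'=-c$. We also have $\partial_{t'}v=\gamma(\partial_t+c\partial_x)u$ and $v^\Sigma-\ext w^\Sigma=u^\Sigma-\ext\eta^\Sigma$. So~\eqref{eq:bound} follows from~\eqref{eq:flux} and Lemma~\ref{le:coer}. For $\nu=0$ we take $z=0$. For $\nu=1$, the bounds on $(\partial_t+c\partial_x)u$ and $\partial_yu$ in $L^2(0<y<1)$ give $\|\eta(t+h,\cdot+ch)-\eta(t)\|_{L^2}\leq C$ for $|h|\leq1$, and this bounds the increments of $z$.

Let $\Sigma$ consist of an arbitrarily long null segment and two horizontal half-lines. For almost every translate, Lemma~\ref{le:coer} gives $z_\Sigma$ with $\|\eta^\Sigma-\nu\Theta(\cdot-z_\Sigma)\|_{H^{1/2}}\leq C$. Let $\nu=1$, fix $L$ large, and suppose that $z_\Sigma\geq2L$. Replace the part $x'<L$ of $\Sigma$ by a horizontal half-line. As the solution is centered, the slip on the new curve is within $C$ of $1$ in $L^2(0,L)$, and within $C$ of $0$ in $L^2(L,2L)$. By Lemma~\ref{le:coer}, it is also within $C$ of a nondecreasing function in $L^2(\R)$. This is impossible for $L$ large. The case $z_\Sigma\leq-2L$ is symmetric, so $\|w^\Sigma\|_{H^{1/2}}\leq C$. The bounds on $w$ follow by Sobolev embedding. Those on $g$ follow from
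\begin{equation}\label{on:g}
|g|\leq C\left(|w|+\nu\jap{x-ct}^{-1}\right)|w|,
\end{equation}
which is a consequence of~\eqref{on:G}.
\end{proof}

\subsection{Limits of translates}
\begin{lemma}\label{le:limit}
Let $u$ be of type $(\nu,c)$ and let $(t_n,x_n)\in\R^2$. Along a subsequence, $(u,\partial_tu)(t_n+t,x_n+\cdot,\cdot)$ converges weakly in $H^1_\loc\times L^2_\loc$ to $(u^*,\partial_tu^*)(t)$, and the slips converge in $L^p_\loc$ for all $p<\infty$, locally uniformly in $t$. Moreover, the following hold.
\begin{enumerate}
\item If $\nu=0$ or if $x_n-z(t_n)$ is bounded, then $u^*$ is a solution of type $(\nu,c)$. If $\nu=1$ and $x_n-z(t_n)\to-\infty$ (respectively $+\infty$), then $u^*$ (respectively $u^*-1$) is a solution of type $0$.
\item If $u$ is nonradiative, or if $|t_n|\to\infty$, then $u^*$ is nonradiative.
\end{enumerate}
\end{lemma}
\begin{proof}
The convergence and (1) follow from Lemma~\ref{le:bounds}, the compactness of the trace map, the Arzel\`a--Ascoli theorem and Proposition~\ref{pr:cauchy}. The slips are bounded in the uniformly local $L^2$ norm, so they converge in $\mathcal S'$. This proves the first case of~(2). For the second case, it suffices to show that
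\begin{equation}\label{eq:L2}
\chi(D)\eta,\ \chi(D)W'(\eta)\in L^2(\R^2)\quad\mbox{for all $\chi\in\cC_c^\infty(\{|\tau|>|\xi|\})$,}
\end{equation}
because a function in $L^2(\R^2)$ with compact spectrum tends to zero at infinity.

Let $\psi=\chi(D)(\partial_t+c\partial_x)u$ and $m=\sqrt{\tau^2-\xi^2}$. By~\eqref{eq:bound}, the functions $\psi$ and $\partial_y^2\psi=-m(D)^2\psi$, and hence $\partial_y\psi$, belong to $L^\infty(\R,L^2(\Pi))$. Let $\Psi=(\psi,\partial_y\psi)$. Then $\Psi|_{y=0}$ is obtained from the value of $\Psi$ at height $y$ by a matrix of multipliers with entries $\tilde\chi\cos(my)$ and $\pm\tilde\chi m^{\pm1}\sin(my)$, where $\tilde\chi$ is a cut-off equal to $1$ near the support of $\chi$. For $L\geq1$ and $y\leq L$, these symbols are $O(1)$ and their derivatives in $\tau$ are $O(L)$. So they act on $L^2(\jap{t/L}^{2}\ud t\ud x)$, and by duality on $L^2(\jap{t/L}^{-2}\ud t\ud x)$, uniformly in $L$. Averaging over $y\in(0,L)$,
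\[
\iint\frac{|\Psi(t,x,0)|^2}{\jap{t/L}^2}\ud t\ud x\leq\frac CL\int\frac{\|\Psi(t)\|_{L^2(\Pi)}^2}{\jap{t/L}^2}\ud t\leq C.
\]
Letting $L\to\infty$, we get $\Psi|_{y=0}\in L^2(\R^2)$. As $\tau+c\xi\neq0$ on the support of $\chi$, we may replace $\chi$ by $\chi/(\tau+c\xi)$, and~\eqref{eq:L2} follows.
\end{proof}

\section{Rigidity of nonradiative solutions}\label{S:3}
\subsection{Heuristic}
A nonradiative solution satisfies $(1+\kappa(D))w=g$, and $g$ is much smaller than $w$ away from the cores. Since $g$ is spacelike, its moments in $x$ are polynomials in $t$. They should therefore vanish, unless they detect a core in uniform motion. Such a core is removed by taking differences along its trajectory. When all the moments vanish, polynomial weights commute with the projection on positive frequencies in $x$. The projected function is holomorphic in two variables, and $(1+\kappa(D))^{-1}$ acts on it as a superposition of complex translations. These can only increase the modulus of the weights $(x-ct+i)^m$. We thus expect weighted estimates with constants independent of $m$, which force $g$ to have compact support in $x$, and then to vanish.

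The proof of Theorem~\ref{th:3} is divided as follows.
\begin{description}
\item[Proposition~\ref{pr:decay}] The slip decays away from the cores.
\item[Proposition~\ref{pr:holo}] The slip is a superposition of complex translates of $g$.
\item[Proposition~\ref{pr:straight}] A solution localized near a timelike line is a travelling wave.
\end{description}
We then treat the solutions of type $0$, and use the outcome for those of type $(1,c)$.

\subsection{Technical estimates}
Let $P_{s,s'}$ be the Poisson convolution with symbol $e^{-s|\alpha|-s'|\beta|}$. It is a contraction on $L^\infty(\R^2)$ and on $L^\infty_tL^2_x$.

\begin{lemma}\label{le:uniq}
Let $r\in L^\infty(\R^2)+L^\infty_tL^2_x$ have its spectrum in $\{\alpha\beta=0\}$. If $P_{s,0}r$ and $P_{0,s}r$ tend to $0$ uniformly as $s\to\infty$, then $r=0$.
\end{lemma}
\begin{proof}
After convolution with a Schwartz function with compact spectrum, we may assume that $(\partial_a\partial_b)^Nr=0$ for some $N$, and that every derivative $\tilde r$ of $r$ is bounded and satisfies the same hypothesis as $r$. If $\partial_a\tilde r=0$, then $\tilde r=P_{s,0}\tilde r\to0$, so $\tilde r=0$. The same holds for $\partial_b$, and we conclude by induction.
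\end{proof}

\begin{lemma}\label{le:mom}
Let $f\in L^\infty_tL^1_x$ be spacelike, with $\int\jap x^j|f(t,x)|\ud x\leq C\jap t^j$. Then $\int x^jf(t,x)\ud x$ is almost everywhere equal to a polynomial in $t$.
\end{lemma}
\begin{proof}
If $\widehat\phi\in\cC_c^\infty(\R\setminus\{0\})$, the Fourier transform of $x\mapsto\int\phi(t)f(t,x)\ud t$ is of class $\cC^j$ and vanishes near $\xi=0$. Thus $\iint\phi(t)x^jf=0$, which means that the spectrum of the moment is contained in $\{0\}$.
\end{proof}

\begin{lemma}\label{le:far}
For any centered solution and any $R\geq1$, it holds
\[
|K|*|g|\leq C,\qquad\left(|K|\ONE_{\max(a,b)>R}\right)*|g|\leq C/R.
\]
\end{lemma}
\begin{proof}
In the region $a\leq b$, $T<b\leq2T$, we have $|K|\leq C\mu(aT)$. Integrating first in $b$ and using~\eqref{eq:null}, this region contributes at most $C\int_0^\infty\mu(aT)\ud a=C/T$. We sum over dyadic $T$ and use the symmetry in $a$ and $b$. On $[0,1]^2$, we use the H\"older inequality in $b$ and $\|K(a,\cdot)\|_{L^{4/3}}\leq Ca^{-3/4}$.
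\end{proof}

\begin{lemma}\label{le:rep}
For a centered nonradiative solution, $w=K*g$. The functions $w$ and $g$ belong to $\cC^{1/4}(\R^2)\cap L^\infty(\R^2)$, and in null coordinates
\begin{equation}\label{eq:holderL1}
\|g(a+h,\cdot)-g(a,\cdot)\|_{L^1}+\|g(\cdot,b+h)-g(\cdot,b)\|_{L^1}\leq C|h|^{1/4}.
\end{equation}
\end{lemma}
\begin{proof}
Functions of $x-ct$ are spacelike, so $w$ and $g$ are spacelike. Let $\chi\in\cC_c^\infty(\{|\xi|>|\tau|\})$. The function $\chi(D)v$ solves $\partial_y^2\chi(D)v=\kappa(D)^2\chi(D)v$ and grows at most polynomially in $y$. Hence $\partial_y\chi(D)v=-\kappa(D)\chi(D)v$, and the boundary condition gives
\begin{equation}\label{eq:symbol}
\chi(D)w=\left(\frac\chi{1+\kappa}\right)(D)g.
\end{equation}
By~\eqref{on:Khat} and the Fubini theorem, $w-K*g$ has its spectrum in $\{\alpha\beta=0\}$. By~\eqref{eq:null}, $|P_{s,0}w|\leq Cs^{-1/2}$ and $|P_{s,0}g|\leq Cs^{-1}$, and likewise for $P_{0,s}$. By Lemma~\ref{le:far}, $K*g$ is a uniform limit of convolutions of $g$ with integrable kernels. So Lemma~\ref{le:uniq} applies and $w=K*g$ is bounded.

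From $\|K(a,\cdot)\|_{L^{4/3}}+a\|\partial_aK(a,\cdot)\|_{L^{4/3}}\leq Ca^{-3/4}$, we get
\[
\int_\R\|K(a+h,\cdot)-K(a,\cdot)\|_{L^{4/3}}\ud a\leq C|h|^{1/4}.
\]
The Young inequality in $b$ and~\eqref{eq:null} then bound $w(a+h,\cdot)-w(a,\cdot)$ by $C|h|^{1/4}$, both in $L^\infty$ and in $L^2$. Finally, write $g=qw$ with $q=\int_0^1G'(\nu\Theta_c+sw)\ud s$. The function $q$ is bounded in $L^2\cap L^\infty$ on null lines, and its increments are controlled by those of $w$ and $\Theta_c$. The bounds on $g$ follow, and the variable $b$ is treated in the same way.
\end{proof}

\subsection{First key estimate}
Distances are measured in the norm $\max(|a|,|b|)$.

\begin{proposition}\label{pr:decay}
Let $u$ be centered and nonradiative. There exists $\epsilon_0\in(0,\frac12)$ with the following property. Let $S$ be the set $\{|w|\geq\epsilon_0\}$, to which we add the line $x=ct$ if $\nu=1$. Then
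\begin{equation}\label{eq:decay}
|w|\leq C\left(1+\dist(\cdot,S)\right)^{-6/5},
\end{equation}
and $w=0$ if $S$ is empty. For $\nu=0$, the constants $\epsilon_0$, $C$ and those of Lemma~\ref{le:rep} depend only on $W$ and on an upper bound for $E$.
\end{proposition}
\begin{proof}
We first improve Lemma~\ref{le:far} by using the cancellation of $K$. For $T\geq1$,
\begin{align*}
&\int_T^{2T}\!\!\int_0^bK(a,b)g(a_0-a,b_0-b)\ud a\ud b\\
&\quad=\int_T^{2T}\!\!\int_0^bK(a,b)\left[g(a_0-a,b_0-b)-g(a_0,b_0-b)\right]\ud a\ud b\\
&\qquad-\int_T^{2T}g(a_0,b_0-b)\int_b^\infty K(a,b)\ud a\ud b.
\end{align*}
By~\eqref{eq:holderL1}, the first term is at most $C\int_0^\infty\mu(aT)a^{1/4}\ud a=CT^{-5/4}$ in absolute value. The second one is $O(T^{-2})$. Thus the part $\max(a,b)>r$ of the convolution $K*g$ is $O(r^{-5/4})$ for $r\geq1$. On the other hand, $\iint_{[0,r]^2}|K|\leq C\log(2+r)$.

Let $\omega(r)$ be the supremum of $|w|$ over the points at distance at least $r$ from $S$. By $w=K*g$ and~\eqref{on:g},
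\[
\omega(2r)\leq C\log(2+r)\left(\omega(r)^2+r^{-2}\right)+Cr^{-5/4},
\]
where $C$ does not depend on $\epsilon_0$. Hence there is $R_0\geq2$ such that, for $r\geq R_0$, the bound $\omega(r)\leq r^{-6/5}$ implies $\omega(2r)\leq(2r)^{-6/5}$. We choose $\epsilon_0=R_0^{-6/5}$. Then $\omega(R_0)\leq\epsilon_0$, and the result follows by induction.
\end{proof}

\subsection{Second key estimate}
Let $\pi_+$ be the projection on positive frequencies in $x$, at fixed time. It is bounded on $L^p$ for $1<p<\infty$, on $L^2\cap\cC^{1/4}$, and on $L^2(\jap x^{2\theta}\ud x)$ for $|\theta|<\frac12$; see~\cite{Ga}. From its kernel, for a polynomial $p$,
\begin{equation}\label{eq:comm}
p\,\pi_+f-\pi_+(pf)=\frac i{2\pi}\int\frac{p(x)-p(\tilde x)}{x-\tilde x}f(\tilde x)\ud\tilde x.
\end{equation}
We shall also use, on an interval $I$ of length at least $1$, the elementary inequality
\begin{equation}\label{eq:interp}
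\|f\|_{L^\infty(I)}\leq C_p\|f\|_{L^p(I)}^{p/(p+4)}\|f\|_{\cC^{1/4}(I)}^{4/(p+4)}.
\end{equation}

Let $u$ be centered and nonradiative, and set $g_+=\pi_+g$, so that $g=2\re g_+$. The function $g_+$ is bounded, and belongs to $\cC^{1/4}$ in $x$ uniformly in $t$. It is the limit in $\mathcal S'$ of smooth truncations of $g$ to $\{\xi\geq\epsilon\}$, so its spectrum lies in the cone
\[
\Gamma_+=\{\xi\geq|\tau|\}=\{\alpha\geq0,\ \beta\leq0\}.
\]
Therefore $g_+(a+is,b-is')=P_{s,s'}g_+(a,b)$ defines a bounded holomorphic extension of $g_+$ to $\{\im a>0,\ \im b<0\}$.

\begin{proposition}\label{pr:holo}
It holds
\begin{equation}\label{eq:Pdecay}
|P_{s,s'}g_+|\leq C(1+s+s')^{-1/4}.
\end{equation}
For any $\theta\in(0,\pi)$ and $\zeta=e^{i\theta}$,
\begin{equation}\label{eq:holo}
w(a,b)=2\re\int_0^\infty\!\!\int_0^\infty K_\zeta(s,s')\,g_+(a+\zeta s,b-\zeta s')\ud s\ud s',
\end{equation}
where $K_\zeta(s,s')=-\zeta^2k(-2i\zeta\sqrt{ss'})$. Moreover, for all $\delta>0$,
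\begin{equation}\label{eq:Kint}
\int_0^\infty\!\!\int_0^\infty|K_\zeta(s,s')|(1+s+s')^{-\delta}\ud s\ud s'<\infty.
\end{equation}
\end{proposition}
\begin{proof}
By~\eqref{eq:null}, $|P_{s,s'}g|\leq C(1+s+s')^{-1}$, and $P_{s,s'}g$ is bounded in $L^\infty_tL^2_x$. So $P_{s,s'}g_+=\pi_+P_{s,s'}g$ is $O((1+s+s')^{-1/2})$ in $L^\infty_tL^4_x$, and~\eqref{eq:interp} gives~\eqref{eq:Pdecay}. Estimate~\eqref{eq:Kint} follows from $|K_\zeta|\leq C_\theta\,\mu(ss')$. In particular, the integral $I$ in~\eqref{eq:holo} converges uniformly and has its spectrum in $\Gamma_+$. Moreover, $P_{s,0}I$ and $P_{0,s}I$ tend to $0$ uniformly as $s\to\infty$.

Let $\lambda=-i\zeta$, so that $\re\lambda>0$. In the interior of $\Gamma_+$, the complex translation in~\eqref{eq:holo} has the symbol $e^{-\lambda(s\alpha+s'|\beta|)}$, and
\[
\iint\lambda^2k(2\lambda\sqrt{ss'})e^{-\lambda(s\alpha+s'|\beta|)}\ud s\ud s'=\frac1{1+\kappa}.
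\]
Indeed, this is~\eqref{eq:laplace} for $\lambda>0$, and the left-hand side is analytic for $\re\lambda>0$. By~\eqref{eq:symbol}, the spectrum of $w-2\re I$ lies in $\{\alpha\beta=0\}$. We conclude by Lemma~\ref{le:uniq}.
\end{proof}

\subsection{Third key estimate}
\begin{proposition}\label{pr:straight}
Let $u$ be a centered nonradiative solution of type $(\nu,c)$, the speed $c\in(-1,1)$ being arbitrary if $\nu=0$. Assume that $|w|\leq C\jap{x-ct}^{-1}$. Then $u=\nu U_c(x-ct-x_0,y)$ for some $x_0$.
\end{proposition}
\begin{proof}
Let $\rho=x-ct$ and let $\|\cdot\|_*$ be the norm of $L^\infty_tL^2_x$. For $h\in\R$, set
\[
w_h(t,x)=w(t+h,x+ch)-w(t,x),\qquad g_h(t,x)=g(t+h,x+ch)-g(t,x).
\]
These are also the increments of $\eta$ and $G(\eta)$. By~\eqref{on:G} and the hypothesis, uniformly in $h$,
\begin{equation}\label{eq:gh}
|g_h|\leq C\jap\rho^{-1}|w_h|,\qquad\|w_h\|_*\leq C.
\end{equation}
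Let $N_m=\sup_h\|\jap\rho^mg_h\|_*$. Then $N_{2/3}<\infty$. We claim that
\begin{equation}\label{eq:iter}
N_{m+2/3}\leq CN_m\quad\mbox{for all $m\in\{\tfrac23,\tfrac43,2,\ldots\}$, with $C$ independent of $m$.}
\end{equation}

\emph{Proof of~\eqref{eq:iter}.} Assume $N_m<\infty$, and write $m=n+\theta$ with $n$ an integer and $\theta\in\{0,\pm\frac13\}$. For $j<n$, the moment $\int\rho^jg_h\ud x$ is bounded uniformly in $t$ and $h$. By Lemma~\ref{le:mom}, it is a polynomial in $t$, so it is a constant $M(h)$. Telescoping gives $M(Nh)=NM(h)$ for all integers $N\geq1$, and thus $M(h)=0$. Let $f=\pi_+g_h$. By~\eqref{eq:comm}, $(\rho+i)^nf=\pi_+((\rho+i)^ng_h)$. The boundedness of $\pi_+$ with the weight $\jap\rho^{2\theta}$ shows that $F=(\rho+i)^mf$ satisfies
\[
\|F\|_*\leq CN_m,\quad\mbox{with $C$ independent of $m$.}
\]

For $q>0$, we have $(\rho+i)^{-q}=c_q\int_0^\infty\lambda^{q-1}e^{i\lambda(\rho+i)}\ud\lambda$, and the frequency of $e^{i\lambda\rho}$ belongs to $\Gamma_+$. So multiplication by $(\rho+i)^{-q}$ preserves the property of having spectrum in $\Gamma_+$. Multiplication by a polynomial does too, and thus $F$ has its spectrum in $\Gamma_+$. It follows that
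\[
P_{s,s'}(e^{i\lambda\rho}F)=e^{i\lambda(\rho+id)}P_{s,s'}F,\quad\mbox{where}\quad d=(1-c)s+(1+c)s'.
\]
Integrating in $\lambda$ with $q=m$, we find $P_{s,s'}f=(\rho+i+id)^{-m}P_{s,s'}F$. Since $|\rho+i+id|\geq\max(\jap\rho,1+d)$, this yields
\[
\|\jap\rho^{m-1/3}P_{s,s'}f\|_*\leq(1+d)^{-1/3}\|F\|_*.
\]
Formula~\eqref{eq:holo} with $\zeta=i$, applied to $w_h$ and $g_h$, and~\eqref{eq:Kint} give $\|\jap\rho^{m-1/3}w_h\|_*\leq CN_m$. Now~\eqref{eq:iter} follows from~\eqref{eq:gh}.

By~\eqref{eq:iter}, $N_m\leq R^m$ for some $R$, and so $g_h$ is supported in $\{|\rho|\leq R\}$. All its moments in $x$ vanish, hence $g_h=0$ and $w_h=K*g_h=0$. Thus the solution $u(t+h,x+ch,y)-u(t,x,y)$ of the wave equation has zero Cauchy data on $\{y=0\}$. It vanishes by the Holmgren theorem. We have shown that
\[
u=V(\gamma(x-ct),y),
\]
where $V$ is a static solution with $V-\nu U\in\cH$. The function $V$ is the harmonic extension of its trace, which is bounded and tends to $0$ at $-\infty$ and to $\nu$ at $+\infty$.

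If $\nu=0$, the Pohozaev identity on the half-disc of radius $R$ gives
\[
\int_{-R}^RW(V(x,0))\ud x\leq R\sum_\pm W(V(\pm R,0))+CR\int_{x^2+y^2=R^2}|\nabla V|^2.
\]
The right-hand side tends to $0$ along a sequence $R\to\infty$, so $V=0$.

If $\nu=1$, we check that $0\leq V\leq1$ by sliding, as in~\cite{GL}. Suppose that the maximum of $V(\cdot,0)$ lies in $(n,n+1]$ for an integer $n\geq1$. It is not equal to $n+1$, by the Hopf lemma and $W'(n+1)=0$. Then the static solution $n+U(\cdot+s,\cdot)$ lies above $V$ for $s$ large. Decreasing $s$, the two traces touch at a finite point, since they differ by at least $1$ at infinity. This contradicts the Hopf lemma. The lower bound is symmetric, and Lemma~\ref{le:U} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{th:3} for solutions of type $0$}\label{s:type0}
Here $w=\eta$ and $|g|\leq Cw^2$. By the Holmgren theorem, it suffices to prove that $w=0$. We argue by contradiction, and denote by $E_0$ the infimum of the energies of the nonradiative solutions of type $0$ with $w\not\equiv0$.

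\subsubsection{Reduction to a single core}
Consider such a solution with $E\leq1$. By Proposition~\ref{pr:decay}, $|w|\geq\epsilon_0$ at some point. At that time, $w$ tends to $0$ at infinity, so $|w|$ takes the value $\epsilon_0$. The H\"older bound then gives a uniform positive lower bound on $\int W(w)$. Hence $E_0>0$, and we fix a nonradiative solution $u$ with $w\not\equiv0$ and $E<2E_0$. Let $S$ be its set from Proposition~\ref{pr:decay}. We claim that, for some $R$,
\begin{equation}\label{eq:single}
|x_1-x_2|\leq|t_1-t_2|+R\quad\mbox{for all $(t_1,x_1),(t_2,x_2)\in S$.}
\end{equation}
Otherwise, there are two sequences in $S$ for which $|x_1-x_2|-|t_1-t_2|\to\infty$. Lemma~\ref{le:limit} provides two nonradiative limits. Their slips are not zero, by equicontinuity, so their energies are at least $E_0$. Given $L$, far enough in the sequences, there is an admissible curve containing the horizontal segments of length $2L$ centered at both points. We average the flux over its translates by $s\in[0,1]$ and pass to the limit by lower semicontinuity. As the flux density is nonnegative, letting $L\to\infty$ gives $E\geq2E_0$, a contradiction.

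Now define
\[
z(t)=\inf_{(t_1,x_1)\in S}(x_1+|t-t_1|),\qquad\rho=x-z(t).
\]
The function $z$ is $1$-Lipschitz, and $|\rho|\leq R$ on $S$ by~\eqref{eq:single}. Hence~\eqref{eq:decay} gives $|w|\leq C\jap\rho^{-6/5}$. For integers $n\geq1$, set
\[
A_n=1+\sup\jap\rho^{n+5/4}|g|.
\]
Since $\frac94<\frac{12}5$, we have $A_1<\infty$.

\subsubsection{Vanishing of the moments}
We claim that if $A_n<\infty$, then the moments $M_j=\int x^jg\ud x$ vanish identically for $j<n$. By Lemma~\ref{le:mom}, $M_0,\ldots,M_n$ are polynomials in $t$. Suppose that $M_j$, with $j<n$, is the first nonzero one. Then $M_j=\int\rho^jg\ud x$ is bounded, so it is a nonzero constant, and
\[
M_{j+1}=(j+1)M_j\,z(t)+\int\rho^{j+1}g\ud x=(j+1)M_j\,z(t)+O(1).
\]
Thus $z(t)=ct+O(1)$ for some $c\in[-1,1]$. If $|c|<1$, Proposition~\ref{pr:straight} gives $u=0$, a contradiction. If $|c|=1$, then for $L$ large, $\int_{|x-ct|<L}|g|\ud x$ is bounded below by a positive constant for all $t$. Integrating in $t$ contradicts the $L^1$ bound~\eqref{eq:null} on null lines. The claim is proved.

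\subsubsection{Iteration of the decay}
Let $\Omega(r)=\sup_{|\rho|\geq r}|g_+|$. We first show that for any $q\in(0,1)$,
\begin{equation}\label{eq:twoconst}
|w|\leq C_q\,\Omega(|\rho|)^q.
\end{equation}
Let $(a,b)$ be a point where $\rho=r\geq0$. As $z$ is $1$-Lipschitz, $\rho\geq r$ on the quadrant $[a,\infty)\times(-\infty,b]$. The harmonic measure of $[a,\infty)$ seen from $a+se^{i\theta}$ is $1-\theta/\pi$. The two-constants theorem, applied in each variable, gives
\[
|g_+(a+\zeta s,b-\zeta s')|\leq C\,\Omega(r)^{(1-\theta/\pi)^2},\qquad\zeta=e^{i\theta}.
\]
We take $\theta$ small, and form a geometric mean of this bound and~\eqref{eq:Pdecay}, with a small exponent on the latter. Then~\eqref{eq:holo} and~\eqref{eq:Kint} give~\eqref{eq:twoconst}. For $\rho<0$, we use the opposite quadrant and $\theta$ close to $\pi$.

Assume $A_n<\infty$. By~\eqref{eq:comm} and the vanishing of the moments,
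\[
(\rho+i)^{n+1}g_+=\pi_+\left((\rho+i)^{n+1}g\right)+\frac i{2\pi}\int\rho^ng\ud x.
\]
For $p>4$, the first term is bounded by $C_pA_n$ in $L^p_x$, and the second one is bounded by $CA_n$. Using~\eqref{eq:interp} on unit intervals contained in $\{|\rho|\geq r\}$, we obtain
\[
\Omega(r)\leq C_p\left(A_n\jap r^{-n-1}\right)^{p/(p+4)}.
\]
Fix $p$ and $q$ such that $2qp/(p+4)=\frac74$. By~\eqref{eq:twoconst} and $|g|\leq Cw^2$,
\[
|g|\leq C\left(A_n\jap\rho^{-n-1}\right)^{7/4},
\]
with $C$ independent of $n$. In other words,
\[
A_{n'}\leq CA_n^{7/4},\quad\mbox{where}\quad n'=\left\lfloor\tfrac{7n+2}4\right\rfloor\quad\mbox{satisfies}\quad n'-\tfrac13\geq\tfrac74\left(n-\tfrac13\right).
\]
Starting from $n_0=1$, we get integers $n_l\geq\frac23(\frac74)^l$ with $\log A_{n_l}\leq C(\frac74)^l$. Hence $A_{n_l}\leq R_1^{n_l}$ for some $R_1$, and $g$ is supported in $\{|\rho|\leq R_1\}$. Since all its moments vanish, $g=0$ and $w=K*g=0$. This contradiction completes the proof.

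\subsection{Proof of Theorem~\ref{th:3} for solutions of type $(1,c)$}
Let $u$ be nonradiative of type $(1,c)$, and let $z$ be given by Lemma~\ref{le:bounds}. First, we prove that $u$ is centered. By~\eqref{on:G}, $|G(s)-n|\leq C|s-n|^2$ for all $s\in\R$ and $n\in\Z$. Thus~\eqref{eq:bound} gives
\begin{equation}\label{eq:L1}
\|G(\eta(t))-\ONE_{x>z(t)}\|_{L^1(\R)}\leq C.
\end{equation}
The function $G(\eta(t+1,x))-G(\eta(t,x))$ is therefore in $L^\infty_tL^1_x$, and it is spacelike. By Lemma~\ref{le:mom}, its integral in $x$ is almost everywhere equal to a constant $-c_*$. Summing along $t_0+\Z$ for a suitable $t_0$ and using~\eqref{eq:L1}, we find $z(t)=c_*t+O(1)$.

Let $\tilde u(t,x,y)=u(t,x+c_*t,y)$. By~\eqref{eq:bound}, $\partial_t\tilde u+(c-c_*)\partial_xU_c$ is bounded in $L^2(\Pi)$, and $\tilde u$ is bounded in $L^2_\loc$. Averaging over $t\in[0,T]$ and letting $T\to\infty$, we get $(c-c_*)\partial_xU_c\in L^2(\Pi)$. So $c_*=c$, and $u$ is centered.

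Second, $x-ct$ is bounded on the set $S$ of Proposition~\ref{pr:decay}. Otherwise, Lemma~\ref{le:limit} and the H\"older continuity of $w$ would produce a nonzero nonradiative solution of type~$0$, contradicting \S\ref{s:type0}. Now~\eqref{eq:decay} gives $|w|\leq C\jap{x-ct}^{-6/5}$, and Proposition~\ref{pr:straight} applies. The proof of Theorem~\ref{th:3} is complete.

\section{Global attraction and scattering}\label{S:4}
\subsection{Proof of Theorem~\ref{th:1}}\label{s:4.1}
Let $z_0$ denote the function given by Lemma~\ref{le:bounds}, and let $|t_n|\to\infty$. By Lemma~\ref{le:limit} and Theorem~\ref{th:3}, along a subsequence, the translates of $u$ by $(t_n,z_0(t_n))$ converge to $U_c(x-ct-x_0,y)$ for some $x_0$. The same results show that translates by $(t_n,x_n)$ converge to $0$ or to $1$ when $x_n-z_0(t_n)$ tends to $-\infty$ or to $+\infty$. Hence
\[
f_n=\eta(t_n)-\Theta_c(\cdot-z_0(t_n)-x_0)\quad\mbox{satisfies}\quad\sup_{|I|=1}\|f_n\|_{L^4(I)}\to0.
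\]
The sequence $(f_n)$ is bounded in $H^{1/2}$. Summing the Sobolev inequality over unit intervals gives
\[
\|f_n\|_{L^4}^4\leq C\sup_{|I|=1}\|f_n\|_{L^4(I)}^2\|f_n\|_{H^{1/2}}^2\to0.
\]
The sequence $(t_n)$ being arbitrary, there are numbers $z_j$, $j\in\Z$, such that $z_j-z_0(j)$ is bounded and $\|\eta(j)-\Theta_c(\cdot-z_j)\|_{L^4}\to0$ as $|j|\to\infty$. The only possible limit of the translates of $u$ by $(j,z_j)$ is then $U_c(x-ct,y)$. In particular, $z_{j+1}-z_j\to c$.

Let $\phi$ be a smooth function equal to $0$ near $0$ and to $1$ near $1$, and set
\[
z(t)=z_j+c(t-j)+(z_{j+1}-z_j-c)\phi(t-j)\quad\mbox{for $t\in[j,j+1]$.}
\]
Then $\dot z\to c$ and $z-z_0$ is bounded. The translates of $u$ by $(t,z(t))$ converge to the travelling wave with profile $U_c$ as $|t|\to\infty$. Together with~\eqref{eq:bound}, this gives~\eqref{eq:th1b}. The above argument, with $z$ in place of $z_0$ and $x_0=0$, gives~\eqref{eq:th1a} for $p=4$. The other exponents follow by interpolation with the bound in $H^{1/2}$.

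\subsection{Proof of Theorem~\ref{th:2}}
By time reversal, it suffices to consider $t\to+\infty$. As in \S\ref{s:4.1}, $\|w(t)\|_{L^p}\to0$ for $2<p<\infty$, and thus $\|g(t)\|_{L^4}\to0$. Following~\eqref{eq:duhamel}, write $w=w_L+w_D$ with $w_D=K*(g\ONE_{t>0})$. By~\eqref{on:Kt} and Lemma~\ref{le:far},
\[
\|w_D(t)\|_{L^\infty}\leq C_R\sup_{t-2R\leq s\leq t}\|g(s)\|_{L^4}+C/R,
\]
so $\|w_D(t)\|_{L^\infty}\to0$. Moreover, $w_L\in L^4(\R^2)$ by~\eqref{eq:kato}.

Let $(\psi,\psi_L,\varphi)$ be either $(w,w_L,g)$ or $(\delta_hw,\delta_hw_L,\delta_hg)$, where $\delta_h$ acts on $x$. Then $\psi=\psi_L+K*(\varphi\ONE_{t>0})$ and $|\varphi|\leq C|\psi|$. Given $\epsilon>0$, by~\eqref{on:G} there is $T$, independent of $h$, such that
\[
|\varphi|\leq(\epsilon+q)|\psi|\quad\mbox{for $t\geq T$, with}\quad\|q\|_{L^4(t>T)}\leq\epsilon.
\]
Here $q=C|w_L|+C|w_L(\cdot,\cdot+h)|$. By~\eqref{on:Khat} and the one-dimensional Sobolev inequality in $a$ and in $b$, convolution with $K$ is bounded from $L^2(\R^2)+L^{4/3}(\R^2)$ to $L^2(\R^2)$. Since $K$ is supported in $\{t\geq0\}$, for any $T'>T$,
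\[
\|\psi\|_{L^2(T<t<T')}\leq\|\psi_L\|_{L^2(\R^2)}+C\|\psi\|_{L^2(0<t<T)}+C\epsilon\|\psi\|_{L^2(T<t<T')}.
\]
We fix $\epsilon$ small. By~\eqref{on:Kt} and the Gronwall lemma, $\|\psi\|_{L^2(0<t<T)}\leq C_T\|\psi_L\|_{L^2(\R^2)}$. Therefore
\[
\|\varphi\|_{L^2(t>0)}\leq C\|\psi_L\|_{L^2(\R^2)},
\]
uniformly in $h$. Squaring, integrating against $h^{-2}\ud h$ and using~\eqref{eq:kato}, we obtain $g\in L^2((0,\infty),H^{1/2})$.

Finally, for any free wave $\Phi$ of norm $1$ in $\EE$, an integration by parts, justified by mollification in $(t,x)$, gives
\[
\Big[\big\langle(u,\partial_tu),(\Phi,\partial_t\Phi)\big\rangle_{\EE}\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int g\,\partial_t\Phi|_{y=0}\ud x\ud t.
\]
By~\eqref{eq:kato}, the right-hand side is at most $C\|g\|_{L^2((t_1,\infty),H^{1/2})}$ in absolute value. So $(u,\partial_tu)(t)$, pulled back to time $0$ by the free evolution, is Cauchy in $\EE$ as $t\to+\infty$. Its limit is the initial value of $v_+$.

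\section{Applications}
\subsection{Sinusoidal and dissociated cores}
The original model of Peierls and Nabarro corresponds to
\[
W(u)=\frac{1-\cos2\pi u}{4\pi^2},\qquad U(x,y)=\frac12+\frac1\pi\arctan\frac x{1+y}.
\]
Theorem~\ref{th:1} shows that this profile and all its subsonic boosts are globally attracting. Assumption~\eqref{on:W} also allows any number of local minima of $W$ in $(0,1)$. The core then consists of partial dislocations joined by stacking faults, and the theorem says that all their relative oscillations die out.

\subsection{Annihilation of dipoles}
\begin{corollary}
Let $L>0$ and $u_1\in L^2(\Pi)$. The solution with data
\[
u(0)=U(\cdot+L,\cdot)-U(\cdot-L,\cdot),\qquad\partial_tu(0)=u_1,
\]
scatters, and $\|\eta(t)\|_{L^2}\to0$ as $t\to\pm\infty$.
\end{corollary}
\begin{proof}
The solution is of type $0$, so Theorem~\ref{th:2} applies. The trace of a free wave belongs to $L^2(\R^2)$ and is uniformly continuous in time with values in $L^2(\R)$. Hence it tends to $0$ in $L^2(\R)$.
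\end{proof}

\subsection{Absence of breathers and of wobbling dislocations}
\begin{corollary}
Let $u$ be a solution of type $(\nu,c)$ such that $u(t+T,x+X,y)=u(t,x,y)$ for some $T>0$ and $X\in\R$. Then $u=\nu U_c(x-ct-x_0,y)$ for some $x_0$.
\end{corollary}
\begin{proof}
The solution equals its translates by $(nT,nX)$. It is nonradiative by Lemma~\ref{le:limit}, and Theorem~\ref{th:3} applies.
\end{proof}

This is in contrast with the one-dimensional sine-Gordon equation, which has both breathers and wobbling kinks.

\end{document}
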